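\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title{The Sharp Lower Bound for the Calabi Functional of a Sasakian Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}

\newcommand{\del}{\partial}
\newcommand{\dbar}{\overline{\del}}
\newcommand{\ddb}{i\del\dbar}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\Cal}{\mathrm{Cal}}
\newcommand{\tr}{\mathrm{tr}}

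\begin{document}

\begin{abstract}
We prove that the lower bound of Collins-Sz\'ekelyhidi for the Calabi
functional of a Sasakian manifold is sharp, for every Reeb field and in
every $L^p$ norm with $1\leq p\leq\infty$. In particular, a Sasakian
manifold is K-semistable if and only if it has compatible metrics whose
scalar curvature is uniformly as close to a constant as we please. As
applications, we show that the infimum of the Calabi functional is
continuous on the Reeb cone, and that K-semistability can be tested
equivariantly.
\end{abstract}

\maketitle

\section{Introduction}

A polarized manifold need not carry a constant scalar curvature K\"ahler
(cscK) metric, and it is natural to ask how close to constant the scalar
curvature can be made. Donaldson~\cite{D} showed that each test
configuration bounds the $L^2$ distance from the scalar curvature to its
average from below, and he conjectured that these bounds, taken together,
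are sharp. The inequality was extended to all $L^p$ norms by
Hisamoto~\cite{H1}, and to orbifolds by Ross-Thomas~\cite{RT}.

Much has been learned since the estimates of Chen-Cheng~\cite{CC}.
Xia~\cite{Xia} proved a version of the conjecture in which smooth metrics
and test configurations are replaced by finite energy potentials and
geodesic rays. Following work of Li~\cite{Li},
Boucksom-Jonsson~\cite{BJ} and Darvas-Zhang~\cite{DZ1},
Trusiani~\cite{Tru} proved the uniform Yau-Tian-Donaldson conjecture by
approximating the non-Archimedean entropy with test configurations. Very
recently Hisamoto~\cite{H2} proved Donaldson's conjecture, for the $L^2$
norm on a polarized manifold. One-sided pointwise bounds for the scalar
curvature were characterized by Sha~\cite{Sha}. Tian-Zhang~\cite{TZ}
constructed metrics with almost constant scalar curvature on a particular
K-semistable fivefold, and showed that K-semistability does not imply a
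lower bound for the K-energy.

In Sasakian geometry, Collins-Sz\'ekelyhidi~\cite{CS} defined
K-semistability for arbitrary Reeb fields and proved the analogue of
Donaldson's $L^2$ inequality. It follows that constant scalar curvature
implies K-semistability. Later work has concentrated on existence.
Sasaki-Einstein metrics are characterized in \cite{CS2}, and He~\cite{He}
showed that constant scalar curvature metrics exist precisely when the
K-energy is proper modulo automorphisms. When the Reeb cone contains a
regular Reeb field, Apostolov-Calderbank-Legendre~\cite{ACL} and
Jubert-Pan~\cite{JP} related extremal metrics to weighted K-stability of
the smooth quotient.

In this paper we turn the inequality of \cite{CS} into an equality. Let
$(Y,\xi)$ be the cone over a compact Sasakian manifold, and let $T$ be a
compact torus of automorphisms containing the Reeb flow. We define
\[
\Cal_p(Y,\xi)=\inf\Vert R-\hat R\Vert_{L^p},
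\]
where the infimum is over smooth $T$-invariant metrics compatible with
$\xi$. Here $R$ is the transverse scalar curvature, $\hat R$ is its
average, and the volume measure is normalized to have mass one. A test
configuration $w$ has a normalized Donaldson-Futaki invariant $\DF(w)$ and
$L^q$ norms $\Vert w\Vert_q$, which we recall in
Section~\ref{sec:kstab}.

\begin{thm}\label{main thm}
Let $(Y,\xi)$ be the cone over any compact Sasakian manifold. Let
$1\leq p\leq\infty$ and $1/p+1/q=1$. Then
\[
\Cal_p(Y,\xi)=\max\left\{0,\ \sup_w\frac{-\DF(w)}{\Vert w\Vert_q}\right\},
\]
where $w$ runs over the $T$-equivariant test configurations of non-zero
norm.
\end{thm}

For $p=2$ the inequality $\geq$ is the main theorem of \cite{CS}. For
$p=2$ and regular $\xi$, the equality is Donaldson's conjecture, proved in
\cite{H2}. As far as we know the equality is new in the remaining cases,
namely for all $p$ when $\xi$ is not regular, and for $p\neq2$ even on
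polarized manifolds. The case $p=\infty$ gives a metric characterization
of K-semistability.

\begin{cor}\label{main cor}
The cone $(Y,\xi)$ is K-semistable if and only if for every
$\epsilon>0$ there is a Sasakian metric compatible with $\xi$ whose scalar
curvature differs from its average by less than $\epsilon$ at every point.
\end{cor}

The proof has two parts. First we show that if the scalar curvature cannot
be made small, then there are long geodesics along which the K-energy
decreases at the expected rate. As in \cite{H2}, we prescribe the scalar
curvature along a continuity path, here a variant of Chen's~\cite{Chen},
and use a topological argument. Our equation is not variational. We only
ask that the prescribed function pair well with the velocity of a
geodesic, and this freedom allows us to treat every $p$.

Second, we must replace these geodesics by test configurations. As in
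Berman-Boucksom-Jonsson~\cite{BBJ} and Li~\cite{Li}, we begin with
Demailly approximation. This does not control the entropy, and the
approximation theorem of \cite{Tru} is formulated for smooth projective
varieties. We instead perturb the approximation by a small multiple of the
log discrepancy. For a nearby rational Reeb field the resulting filtration
is governed by an adjoint ring, so it is finitely generated by
\cite{BCHM}, and its entropy can be estimated directly for the original
Reeb field. This is an algebraic counterpart of the $\beta$-entropy and
the Aubin-Yau deformations of Darvas-Zhang~\cite{DZ1,DZ2}. The use of
adjoint rings to improve test configurations goes back to Li-Xu~\cite{LX}.
The new test configurations lie above the geodesics, which controls all of
their norms at once.

Section 2 collects background material. In Section 3 we construct the
destabilizing geodesics. In Section 4 we identify the Donaldson-Futaki
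invariant with a slope of the K-energy and deduce the inequality $\geq$.
In Section 5 we construct the test configurations and prove
Theorem~\ref{main thm}. Section 6 contains Corollary~\ref{main cor} and
further applications.

\section{Background}

\subsection{Sasakian geometry}
Let $S$ be a compact connected Sasakian manifold of dimension
$2n+1\geq3$. Its cone, with the vertex added, is a normal affine variety
$Y$, and $Y^*=Y\setminus\{0\}$ is smooth. We write $r$ for the radial
function, so that $S=\{r=1\}$, and $\vartheta$ for the contact form. The
coordinate ring decomposes under $T$ as $\cH=\bigoplus\cH_\alpha$. An
element $f\in\cH_\alpha$ is called \emph{homogeneous}, of degree
$\lambda(f)=\alpha(\xi)$.

The Reeb cone is the open set of $\zeta\in\mathrm{Lie}(T)$ which are
positive on all non-zero weights. Since $\cH$ is finitely generated,
$\alpha(\zeta)/\alpha(\xi)\to1$ uniformly in $\alpha$ as $\zeta\to\xi$.
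Each $\zeta$ in the Reeb cone has a radial function with the same link
$S$. If $\zeta$ is rational, the quotient of $Y^*$ by the corresponding
$\C^*$-action is an orbifold. Its underlying projective variety $X$ and
branch divisor $\Delta$ form a klt pair. There is an ample $\Q$-line
bundle $L$ such that, for sufficiently divisible $d$, the sections of $dL$
are the functions of $\zeta$-degree $d$. The canonical bundle of $Y^*$ is
the equivariant pull-back of $K_X+\Delta$.

We set $\omega=\ddb\log r^2$, and let $\cP$ be the space of smooth
$T$-invariant functions $u$ on $S$ such that $\omega_u=\omega+\ddb u$ is
transversally positive. Functions on $S$ are extended to $Y^*$ to be
constant along the rays. The $T$-invariant compatible metrics are then
those with radial function $re^{u/2}$, $u\in\cP$. We write $\mu_u$ for the
probability measure proportional to $\omega_u^n\wedge\vartheta$, and
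$\mu=\mu_0$. Let $R_u=\tr_u\Ric(\omega_u)$ be the transverse scalar
curvature. The Riemannian scalar curvature of the link is $4R_u-2n$.

\subsection{Energy functionals and geodesics}
Let $V=\int_S\omega^n\wedge\vartheta$. For a closed basic $(1,1)$-form
$\theta$, write $\bar\theta$ for the average of $\tr_u\theta$, and set
\begin{gather*}
E(u)=\frac{1}{(n+1)V}\sum_{j=0}^n\int u\,\omega_u^j\wedge\omega^{n-j}
\wedge\vartheta,\\
E^\theta(u)=\frac1V\sum_{j=0}^{n-1}\int u\,\theta\wedge\omega_u^j\wedge
\omega^{n-1-j}\wedge\vartheta,\qquad J^\theta=E^\theta-\bar\theta E,\\
I(u,v)=\int(u-v)(d\mu_v-d\mu_u),\qquad
\Ent(u)=\int\log\frac{\mu_u}{\mu}\,d\mu_u .
\end{gather*}
The functionals $I$, $\Ent$ and $J^\omega$ are non-negative. With
$\Ric=\Ric(\omega)$, the K-energy is $M=\Ent-J^{\Ric}$, and its variation
is $-\int\dot u(R_u-\hat R)d\mu_u$. We will use Jensen's inequality in the
form
\begin{equation}\label{Jensen}
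\int G\,d\mu_u\leq\Ent(u)+\log\int e^Gd\mu .
\end{equation}

A path $u_t$ is a \emph{subgeodesic} if $\log r^2+u_t$ is
plurisubharmonic in $(y,\tau)$, where $t=-\log|\tau|^2$. By
Guan-Zhang~\cite{GZ}, any two elements of $\cP$ are joined by a weak
geodesic $u_t$, $0\leq t\leq\ell$. It is the largest subgeodesic whose
boundary values are at most the given ones. It has bounded Laplacian in
all variables, and is a $C^1$ limit of smooth $\epsilon$-geodesics. From
this approximation one sees, as in Berndtsson~\cite{Bern}, that $E(u_t)$
is affine, and that
\begin{equation}\label{law}
(\dot u_0)_*\mu_{u_0}=(\dot u_\ell)_*\mu_{u_\ell}.
\end{equation}
The mean of this measure is the slope of $E$. By the Sasakian
version~\cite{JZ,vC} of the theorem of Berman-Berndtsson~\cite{BB}, the
functional $M+J^\theta$ is convex along the geodesic for $\theta\geq0$,
and
\begin{equation}\label{subslope}
\frac{(M+J^\theta)(u_\ell)-(M+J^\theta)(u_0)}{\ell}\geq
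-\int\big(R_{u_0}-\hat R-\tr_{u_0}\theta+\bar\theta\big)\dot u_0\,
d\mu_{u_0}.
\end{equation}

The next lemma applies to elements of $\cP$ and to the points of weak
geodesics. Throughout the paper $\gamma=2^{-n}$.

\begin{lem}\label{energy lem}
Let $a,b,c,d\leq0$ be potentials on which $E\geq-K$. Then, with constants
$C$ independent of $K$:
\begin{enumerate}
\item $\int(a-b)d\mu_a\leq E(a)-E(b)\leq\int(a-b)d\mu_b$, and each of
$-\int a\,d\mu_a$, $I(a,b)$ and $|J^\theta(a)|$ is at most $CK$.
\item If $a+A\geq b$ for a constant $A$, then
\[ |J^\theta(a)-J^\theta(b)|\leq C\int(a+A-b)\,d\mu_{(a+b)/3}.\]
\item $\left|\int(a-b)(d\mu_c-d\mu_d)\right|\leq
C\,I(a,b)^\gamma I(c,d)^\gamma K^{1-2\gamma}$.
\item For every $m>0$, $\int e^{-ma}d\mu$ is bounded in terms of $m$ and
$K$.
\end{enumerate}
\end{lem}

\begin{proof}
Items (1) and (3) are standard consequences of Stokes' theorem and the
Cauchy-Schwarz inequality, and the proofs apply unchanged to basic forms;
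see \cite[Section 1]{BBEGZ}, \cite[Appendix]{BBJ} and \cite{HL}. For (2),
use the cocycle formulas for $E$ and $E^\theta$, and note that $\omega$,
$\omega_a$ and $\omega_b$ are all at most $3\omega_{(a+b)/3}$.

For (4) we may assume that $a$ is smooth. Let $Z=\int e^{-ma}d\mu$, and
solve $\mu_z=Z^{-1}e^{-ma}\mu$ with $\sup z=0$, using \cite{EKA}. Then
$\log Z=-m\int a\,d\mu_z-\Ent(z)$. By (1) and (3), the first term is at
most $C_{m,K}(1+|E(z)|)^{1-\gamma}$. Skoda's theorem gives a uniform
$\delta>0$ with $\int e^{-\delta z}d\mu\leq C$, so \eqref{Jensen} gives
$\Ent(z)\geq\delta|E(z)|-C$. Hence $Z$ is bounded.
\end{proof}

We also need the Sasakian form of the Chen-Cheng estimates.

\begin{thm}[\cite{CC}; \cite{He}, Theorem 2]\label{CC thm}
Suppose that $u\in\cP$, $\sup u=0$, and $R_u=\tr_u\theta+h$. Then
$\omega_u\geq C^{-1}\omega$ and $\Vert u\Vert_{C^{3,1/2}}\leq C$, where
$C$ depends only on the background metric and on upper bounds for
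$\Ent(u)$, $\sup|\theta|$ and $\sup|h|$.
\end{thm}

\subsection{K-stability for polarized affine varieties}\label{sec:kstab}
Following \cite{CS}, a $T$-equivariant test configuration is given by
non-constant homogeneous generators $f_1,\ldots,f_l$ of $\cH$, together
with weights $w_1,\ldots,w_l$. In \cite{CS} the $f_i$ need only generate
in high degrees, which makes no difference to the invariants below. We
allow rational weights, since the invariants are homogeneous in the
weights.

For $f\in\cH$, let $w(f)$ be the largest $a$ such that $f$ is a linear
combination of monomials in the $f_i$ of weight at least $a$. We denote
the test configuration by $w$. Its total space is the spectrum of the Rees
algebra, which is spanned by the $\tau^{-a}f$ with $a\leq w(f)$. The
central fibre $Y_0$ is the spectrum of the associated graded ring, and the
grading is generated by a vector field $\eta$.

Let $\{s_j\}$ be a homogeneous basis of $\cH$ adapted to the filtration.
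By \cite[Section 4]{CS}, as $s\to0$ we have
\begin{align*}
\sum_je^{-s\lambda(s_j)}&=\frac{a_0n!}{s^{n+1}}+\frac{a_1(n-1)!}{s^n}
+\cdots,\\
\sum_jw(s_j)e^{-s\lambda(s_j)}&=\frac{b_0(n+1)!}{s^{n+2}}
+\frac{b_1n!}{s^{n+1}}+\cdots,
\end{align*}
with coefficients depending smoothly on $\xi$, and $\hat R=2a_1/a_0$. The
first expansion also holds for the Reeb fields $\xi-\epsilon\eta$ on
$Y_0$. By the continuity theorem for Laplace transforms, the numbers
$w(s_j)/\lambda(s_j)$ with $0<\lambda(s_j)\leq k$ therefore
equidistribute, as $k\to\infty$, to a compactly supported probability
measure $\nu_w$. This is the Duistermaat-Heckman measure. It is
characterized by the identity
\begin{equation}\label{DH}
a_0(\xi-\epsilon\eta)=a_0(\xi)\int(1-\epsilon x)^{-n-1}d\nu_w(x)
\end{equation}
for small $\epsilon$.

\begin{defn}
For a probability measure $\nu$ on $\R$, let
$\Vert\nu\Vert_q=\inf_{b\in\R}\Vert x-b\Vert_{L^q(\nu)}$. For a test
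configuration, let
\[
\DF(w)=\frac{2}{a_0}\left(\frac{a_1}{a_0}b_0-b_1\right),\qquad
\Vert w\Vert_q=\Vert\nu_w\Vert_q .
\]
We call $(Y,\xi)$ \emph{K-semistable} if $\DF(w)\geq0$ for every test
configuration that is equivariant for the closure of the Reeb flow.
\end{defn}

In the notation of \cite{CS}, $\DF(w)=2Fut/a_0$ and
$\Vert w\Vert_2^2=\Vert\eta\Vert_\xi^2/a_0$. The next lemma is a weak form
of the Brunn-Minkowski property of $\nu_w$; compare \cite{BHJ1}.

\begin{lem}\label{top lem}
Suppose that $w\leq0$, that $w(f)=0$ for some non-constant homogeneous
$f$, and that the mean of $\nu_w$ is at least $-1$. Then
$\nu_w([-6s,0])\geq s^{n+1}/2$ for $0<s<1/2$.
\end{lem}

\begin{proof}
By Markov's inequality, for large $k$ at least half of the $s_j$ of degree
at most $sk$ satisfy $w(s_j)\geq-3\lambda(s_j)$. Multiply these by
$f^{\lfloor(1-s)k/\lambda(f)\rfloor}$. The products are linearly
independent, have degree at most $k$, and satisfy $w\geq-6s\lambda$. The
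number of basis elements of degree at most $k$ is asymptotic to a multiple
of $k^{n+1}$, so the claim follows.
\end{proof}

\section{The Calabi Functional and Destabilizing Geodesics}

Fix $p$ and $q$. For $K\geq1$ and a probability measure $\nu$ on $\R$ with
finite first moment, define
\[
\cN_K(\nu)=\sup\left\{\int xf\,d\nu\ :\ \int f\,d\nu=0,\
\Vert f\Vert_{L^p(\nu)}\leq1,\ |f|\leq K\right\}.
\]
By duality, $\cN_K(\nu)$ increases to $\Vert\nu\Vert_q\in[0,\infty]$ as
$K\to\infty$. Taking conditional expectations under a coupling shows that
$\cN_K$ is $K$-Lipschitz for the Wasserstein distance $W_1$. It is also
invariant under translations, and homogeneous under dilations.

For $u\in\cP$, let $\mathsf v(u)=\dot u_1$ be the final velocity of the
geodesic $u_t$, $0\leq t\leq1$, from $0$ to $u$. Set
$\nu(u)=\mathsf v(u)_*\mu_u$. Let $\cP^2$ be the space of $T$-invariant
$C^2$ functions with $\omega_u>0$, with the $C^2$ topology.

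\begin{lem}\label{vel lem}
The map $\mathsf v$ extends to a continuous map $\cP^2\to C^0(S)$.
\end{lem}

\begin{proof}
Let $u,u'\in\cP$ lie in a small neighborhood of a point of $\cP^2$, and
put $\delta=A\Vert u-u'\Vert_{C^2}$. For a fixed large $A$, and a small
enough neighborhood, we have $\delta\leq1$, and $z=u+(u'-u)/\delta$ is a
uniformly bounded element of $\cP$. The path
\[
(1-\delta)u_t+\delta z-\delta(1-t)\sup|z|
\]
is a subgeodesic. It is non-positive at $t=0$ and equals $u'$ at $t=1$.
It therefore lies below $u'_t$, and comparing derivatives at $t=1$ gives
$\mathsf v(u')\leq(1-\delta)\mathsf v(u)+\delta\sup|z|$. Since
$|\mathsf v(u)|\leq\sup|u|$, by symmetry $\mathsf v$ is Lipschitz on the
smooth elements of this neighborhood. These are dense.
\end{proof}

\begin{prop}\label{unbounded prop}
Let $0<c<\Cal_p(Y,\xi)$ and $K\geq1$. Then $E$ is unbounded below on the
set
\[
\mathcal S=\{u\in\cP\ :\ \sup u=0,\quad M(u)+c\,\cN_K(\nu(u))\leq1\}.
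\]
\end{prop}

\begin{proof}
We first choose a map $u\mapsto f(u)$ from $\cP^2/\R$ to the smooth
$T$-invariant functions, continuous in every $C^k$ norm, such that
\begin{equation}\label{selection}
\begin{gathered}
\int f(u)\,d\mu_u=0,\qquad |f(u)|<cK+1,\qquad
\Vert f(u)\Vert_{L^p(\mu_u)}<\Cal_p(Y,\xi),\\
\int f(u)\mathsf v(u)\,d\mu_u>c\,\cN_K(\nu(u))-1 .
\end{gathered}
\end{equation}
Given $u_*$, take an almost optimal function in the definition of
$\cN_K(\nu(u_*))$, compose it with $\mathsf v(u_*)$, and multiply by $c$.
Approximate the result by a smooth invariant function $f_*$, without
increasing its sup norm. By Lemma~\ref{vel lem}, the function
$f_*-\int f_*d\mu_u$ satisfies \eqref{selection} for all $u$ near $u_*$.
The conditions are convex in $f$, so a locally finite partition of unity
on the metric space $\cP^2/\R$ gives the required map.

Fix $\Lambda>0$ such that $\theta=\Ric+\Lambda\omega$ is positive. Let
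$\mathcal B$ be the Banach space of $T$-invariant $C^{3,1/2}$ functions of
$\mu$-average zero. For $G\in\mathcal B$, the transverse Aubin-Yau
theorem~\cite{EKA} gives a unique solution $u$ of
$\mu_u=e^{\Lambda u+G}\mu$. Define $\mathcal T(G)\in\mathcal B$ by
\[
\Delta_u\mathcal T(G)=\tr_u\theta-\bar\theta-f(u).
\]
This is solvable because the right side has $\mu_u$-average zero. As $G$
ranges over a bounded set, Yau's estimates bound $u$ in $C^{5,1/2}$ and
keep $\omega_u$ uniformly positive. So $u$ stays in a compact subset of
$\cP^2$, and $f(u)$ is bounded in every $C^k$. By the Schauder estimates,
$\mathcal T$ is continuous and compact.

Suppose that $G=s\mathcal T(G)$ with $0<s\leq1$. Elliptic regularity shows
that $u$ is smooth. Since $R_u=\tr_u\Ric-\Delta_u(\Lambda u+G)$, we have
\begin{equation}\label{path}
R_u-\hat R=(1-s)(\tr_u\theta-\bar\theta)+sf(u).
\end{equation}
Apply \eqref{subslope}, with the form $(1-s)\theta$, to the geodesic from
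$u$ to $0$. Its initial velocity is $-\mathsf v(u)$, so we get
\[
s\left(M(u)+\int f(u)\mathsf v(u)\,d\mu_u\right)
+(1-s)(M+J^\theta)(u)\leq0 .
\]
Now $M+J^\theta=\Ent+\Lambda J^\omega\geq0$. Hence \eqref{selection}
implies that $u-\sup u\in\mathcal S$.

Assume that $E$ is bounded on $\mathcal S$. Then so is
$\Ent=M+J^{\Ric}$. Theorem~\ref{CC thm}, applied to \eqref{path}, bounds
$u-\sup u$ in $C^{3,1/2}$ and keeps $\omega_u$ uniformly positive,
independently of $s$. As before $f(u)$ is bounded in every $C^k$, and the
equation $G=s\mathcal T(G)$ bounds $G$ in $\mathcal B$. By Schaefer's
fixed point theorem \cite[Theorem 11.3]{GT}, there is a solution with
$s=1$. It satisfies $R_u-\hat R=f(u)$, which contradicts the bound on
$\Vert f(u)\Vert_{L^p}$ in \eqref{selection}.
\end{proof}

\begin{prop}\label{geod prop}
Let $0<c<\Cal_p(Y,\xi)$. There are geodesics $u^j_t$,
$0\leq t\leq\ell_j$, with $\ell_j\to\infty$, such that
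\begin{equation}\label{normalized}
u^j_0=0,\qquad\sup u^j_t=0,\qquad E(u^j_t)=-t,
\end{equation}
and such that, writing $\nu_j=(\dot u^j_0)_*\mu$,
\[
M(u^j_t)\leq-\big(c\,\cN_j(\nu_j)-\ell_j^{-1}\big)t .
\]
\end{prop}

\begin{proof}
Apply Proposition~\ref{unbounded prop} with $K=j$ to find
$u^j\in\mathcal S$ with $\ell_j=-E(u^j)\geq j$. Parametrize the geodesic
from $0$ to $u^j$ by $[0,\ell_j]$. The maximum principle gives
$u^j\leq u^j_t\leq0$, so \eqref{normalized} holds. By \eqref{law},
$\cN_j(\nu(u^j))=\ell_j\cN_j(\nu_j)$. The last inequality follows from the
convexity of $M$.
\end{proof}

\section{The K-energy and the Donaldson-Futaki Invariant}

Let $w$ be a test configuration, and write $\lambda_i=\lambda(f_i)$. We
define its \emph{potentials} $\psi_t$, $t\geq0$, by the equation
\[
\sum_i|f_i|^2e^{w_it-\lambda_i\psi_t}=1\quad\text{on }S.
\]
To interpret this, let $\xi$ act on $\C^l$ with weights $\lambda_i$, and
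let $\rho$ be the radial function whose link is the unit sphere. Then
$r^2e^{\psi_t}$ is the pull-back of $\rho^2$ under the embedding
$(e^{w_it/2}f_i)_i$. Hence $\psi_t$ is a smooth subgeodesic in $\cP$. It
describes the induced Sasakian structure on the link $S_t$ of the image
$Y_t\subset\C^l$, and $\dot\psi_t$ corresponds to the restriction to $S_t$
of
\[
H=\frac{\sum w_i|z_i|^2}{\sum\lambda_i|z_i|^2}.
\]

We record three estimates on $S$, with constants independent of $t\geq0$:
\begin{gather}
\psi_t=\max_i\frac{\log|f_i|^2+w_it}{\lambda_i}+O(1),\label{max}\\
|f|^2e^{w(f)t}\leq C_fe^{\lambda(f)\psi_t}
\quad\text{for homogeneous }f,\label{section bound}\\
\frac{\mu_{\psi_t}}{\mu}\asymp\sum_B|df_B|^2e^{w_Bt-\lambda_B\psi_t}.
\label{jacobian}
\end{gather}
Here $B$ runs over the subsets of $\{1,\ldots,l\}$ of size $n+1$. We write
$df_B=\bigwedge_{i\in B}df_i$, and $w_B$, $\lambda_B$ for the
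corresponding sums. The first estimate is immediate, and the second
follows by writing $f$ in terms of monomials. For the third, note that the
forms $\rho^{-2}\ddb\rho^2$ and
$\sum\rho^{-2\lambda_i}i\,dz_i\wedge d\bar z_i$ are positive and scale
invariant, hence comparable. Now pull back their $(n+1)$-st powers.

\begin{lem}\label{DH lem}
As $\ell\to\infty$, $E(\psi_\ell)/\ell$ converges to the mean of $\nu_w$.
If $u\in\cP$ and $z_t$, $0\leq t\leq\ell$, is the geodesic from $u$ to
$\psi_\ell$, then the measures $(\dot z_0)_*\mu_u$ have uniformly bounded
support and converge weakly to $\nu_w$.
\end{lem}

\begin{proof}
The currents $[Y_t]$ converge to the cycle of $Y_0$. So the distribution
of $H$ on $S_t$ converges to its distribution on the link of this cycle.
For any Reeb field on $Y_0$, the coefficient $a_0$ is a dimensional
multiple of the volume of the link (compare \cite{MSY}). Indeed, for
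rational Reeb fields both compute the degree in a weighted projective
space, and both are continuous. Replacing $\xi$ by $\xi-\epsilon\eta$
multiplies the volume form by $(1-\epsilon H)^{-n-1}$. Thus \eqref{DH}
shows that $(\dot\psi_t)_*\mu_{\psi_t}\to\nu_w$. Taking means gives the
first claim.

For a constant $A$ independent of $\ell$, the subgeodesic
$\psi_t-A(1-t/\ell)$ lies below $z_t$, with equality at $t=\ell$. Together
with the convexity of $z_t$, this gives
\[
(\psi_\ell-u)/\ell\leq\dot z_\ell\leq\dot\psi_\ell+A/\ell .
\]
In particular $\dot z_\ell$ is uniformly bounded. The integrals of
$\dot z_\ell$ and $\dot\psi_\ell$ against $\mu_{\psi_\ell}$ both tend to
the mean of $\nu_w$. So their difference tends to zero in
$L^1(\mu_{\psi_\ell})$, and we conclude by \eqref{law}.
\end{proof}

For polarized manifolds the next result is contained in \cite{BHJ2}. We
explain why it holds for all Reeb fields.

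\begin{prop}\label{slope prop}
If $Y_0$ is reduced, then $M(\psi_t)/t\to\DF(w)$.
\end{prop}

\begin{proof}
Suppose first that $\xi$ is rational. By scaling we may assume that it
generates an effective $\C^*$-action, and that the $w_i$ are integers.
Since $Y$ is normal and $Y_0$ is reduced, the total space is normal. Its
quotient by this action, compactified trivially over
$\infty\in\mathbb P^1$, is a normal test configuration $(\cX,\cL)$ for
$(X,L)$. Near a general point of any component of $Y_0$, the invariant
function $\tau$ is a local equation for that component. So the action is
free there, and the branch divisor $\Delta_\cX$ is the closure of
$\Delta\times\C^*$.

By \cite[Section 4]{CS}, $a_1$ and $b_1$ are the averaged subleading
Riemann-Roch coefficients of $\lfloor kL\rfloor$ and of the total weight.
The average over $k$ of twice the fractional part of $k\cL$ is
$\Delta_\cX$. The Riemann-Roch formula for normal varieties, applied as in
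\cite[Section 3]{BHJ1}, therefore gives
\begin{equation}\label{intersection}
\DF(w)=\frac{1}{L^n}\left((K_{\cX/\mathbb P^1}+\Delta_\cX)\cdot\cL^n
+\frac{\hat R}{n+1}\cL^{n+1}\right).
\end{equation}

By \eqref{max} and \eqref{jacobian}, there is an equivariant resolution
$\cZ$, dominating $\cX$ and $X\times\mathbb P^1$, on which
\[
\log(\mu_{\psi_t}/\mu)=-\log|s_D|^2+O(1)
\]
for a $\Q$-divisor $D$. This divisor is supported on the central fibre,
because the left side is locally bounded for $\tau\neq0$. Let
$\pi:\cZ\to X$ be the projection. The volume forms $\mu_{\psi_t}$ thus
define a locally bounded metric on $\mathcal K=\pi^*(K_X+\Delta)+D$. Near
a general point of any component of $\cX_0$, they extend to a smooth
positive relative volume form. Hence $\mathcal K$ pushes forward to
$K_{\cX/\mathbb P^1}+\Delta_\cX$.

Up to constants and the factor $L^n$, the functions
$(\Ent-E^{\Ric})(\psi_t)$ and $(n+1)E(\psi_t)$ are the metrics on the
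Deligne pairings $\langle\mathcal K,\cL,\ldots,\cL\rangle$ and
$\langle\cL,\ldots,\cL\rangle$. Replace the metrics on $\mathcal K$ and
$\cL$, one at a time, by smooth metrics on $\cZ$, the latter semipositive.
After integrating by parts, each replacement changes the pairings by the
integral of a bounded function against a measure of bounded mass. For
smooth metrics the slopes of the pairings are the intersection numbers
$\mathcal K\cdot\cL^n$ and $\cL^{n+1}$, by \cite[Section 3]{BHJ2}. The
projection formula and \eqref{intersection} now prove the proposition for
rational $\xi$.

In general, let $\zeta$ be a rational Reeb field with
$\delta=|\zeta-\xi|$ small, and mark the associated objects with a prime.
Both $dM(\psi_t)/dt=-\int_{S_t}(R-\hat R)H$ and $dM'(\psi'_t)/dt$ are
integrals over the same CR manifold $S_t$. The two contact forms differ by
the factor
\[
\phi=\frac{\sum\lambda_i'|z_i|^2}{\sum\lambda_i|z_i|^2},
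\]
which is $1+O(\delta)$ in $C^2$ of the ambient sphere. By the
transformation law for the Webster curvature~\cite{Lee}, $R'-\phi R$ is a
linear combination of the basic Laplacian of $\phi$ on $S_t$ and of
$|\nabla\phi|^2/\phi$. This Laplacian is the trace of the ambient form
$\ddb\phi$ over the complex tangent spaces of $S_t$. Thus
$|R'-\phi R|\leq C\delta$, uniformly in $t$.

The Gauss equation gives $R\leq C$ on $S_t$. Since the average of $R$ is
fixed, the average of $|R|$ is bounded. The Hamiltonians $H$, $H'$ differ
by $O(\delta)$, and the ratio of the volume forms is $1+O(\delta)$. It
follows that
\[
\left|\frac{d}{dt}M(\psi_t)-\frac{d}{dt}M'(\psi'_t)\right|\leq C\delta
\]
for all $t$. Since $\DF(w)$ is continuous in the Reeb field, we conclude
by letting $\zeta\to\xi$.
\end{proof}

\begin{prop}\label{lower prop}
For every $u\in\cP$ and every $T$-equivariant test configuration $w$,
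\[
\Vert R_u-\hat R\Vert_{L^p(\mu_u)}\Vert w\Vert_q\geq-\DF(w).
\]
\end{prop}

\begin{proof}
Let $w^*(f)=\lim_kw(f^k)/k$. By Rees' valuation theorem, the Rees algebra
of $w^*$ is the normalization of a base change of that of $w$; see
\cite{BHJ1}. Thus $w^*$ is a test configuration with reduced central
fibre. Since normalization is finite, $w\leq w^*\leq w+C$. It follows that
$w$ and $w^*$ have the same $b_0$ and the same measure $\nu$, and that
$b_1(w^*)\geq b_1(w)$. So we may assume that $Y_0$ is reduced.

For the geodesic $z_t$ from $u$ to $\psi_\ell$, the inequality
\eqref{subslope} and H\"older's inequality give
\[
\frac{M(\psi_\ell)-M(u)}{\ell}\geq
-\Vert R_u-\hat R\Vert_{L^p(\mu_u)}\Vert(\dot z_0)_*\mu_u\Vert_q .
\]
If $q<\infty$, let $\ell\to\infty$ and use Lemma~\ref{DH lem} and
Proposition~\ref{slope prop}. The case $q=\infty$ follows by letting
$p\to1$.
\end{proof}

\section{Test Configurations from Geodesics}

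We begin by fixing some data. Let $x_b$ be finitely many non-constant
homogeneous generators of $\cH$. Since $Y^*$ is quasi-affine, there are
finitely many homogeneous algebraic sections $\sigma_a$ of $K_{Y^*}^{-1}$
with no common zero. Let $\kappa_a$ be their weights. Fix an integer
$\Lambda\geq1$ such that $\Ric+\Lambda\omega>0$ and
$\Lambda>\kappa_a(\xi)$ for all $a$.

Our first lemma is Demailly's approximation argument~\cite{Dem2}, arranged
so that the degrees stay in an interval of fixed length. Write
$\mathbb D$ for the unit disc.

\begin{lem}\label{Demailly lem}
There is a constant $c_1$ with the following property. Let $u_t\leq0$,
$t>0$, be a $T$-invariant subgeodesic, possibly singular but not
identically $-\infty$, and let $m\geq1$. Then there are finitely many
homogeneous $g_i$ with $m<\lambda(g_i)<m+c_1$, and integers $k_i\geq0$,
such that $\Phi_t=\max_i(\log|g_i|^2-k_it)$ satisfies
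\[
mu_t\leq\Phi_t+O(1)\ \text{ for }t\geq1,\qquad
\int_0^\infty e^{-t}\int_Se^{\Phi_t-mu_t}d\mu\,dt<\infty .
\]
\end{lem}

\begin{proof}
The function $U=\log r^2+u_t$ extends to a plurisubharmonic function on
$Y^*\times\mathbb D$. The volume form $d\mu\,dr/r$ on $Y^*$ has Ricci form
$\Ric$. For a constant $c_0$, consider the norm
\[
\Vert G\Vert^2=\int_{Y^*\times\mathbb D}|G|^2e^{-mU}r^{-2\Lambda}
(1+r^2)^{-c_0}\,d\mu\,\frac{dr}{r}\,i\,d\tau\wedge d\bar\tau .
\]
We claim that $c_0$ can be chosen, independently of $m$ and $u$, so that
for each $(x,\tau_0)\in S\times\mathbb D$ there is a holomorphic $G$ with
$|G(x,\tau_0)|^2=e^{mU(x,\tau_0)}$ and $\Vert G\Vert\leq C$.

Take a coordinate ball of fixed size centered at $x$, with coordinate $y$.
The Ohsawa-Takegoshi theorem gives a function $G_0$ on the product of this
ball with $\mathbb D$, with the required value and with bounded norm for
the weight $mU$. Let $\chi$ be a cut-off function on the ball, equal to
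$1$ near $x$. We solve $\dbar G_1=G_0\dbar\chi$ using the weight
\[
mU+\Lambda\log r^2+c_0\log(1+r^2)+|\tau|^2+(n+1)\chi\log|y|^2 .
\]
The form $\ddb\log(1+r^2)$ is positive on $Y^*$. So for large $c_0$, the
curvature of this weight plus $\Ric$ dominates a fixed K\"ahler form. The
manifold $Y^*\times\mathbb D$ carries a complete K\"ahler metric, and
therefore the $L^2$ estimate of \cite{Dem1} gives a solution of bounded
norm. It vanishes on $\{x\}\times\mathbb D$, and $G=\chi G_0-G_1$ proves
the claim.

By normality $G$ extends over the vertex. Expand it as a sum of terms
$g\tau^k$ with $g$ homogeneous, which are mutually orthogonal. The radial
integral shows that such a term has finite norm only if
$0<\lambda(g)-m-\Lambda<c_0$. Put $c_1=\Lambda+c_0$. In each of the
finitely many weight spaces in this range, consider those $g$ for which
some $g\tau^k$ has finite norm, filtered by the least such $k$. Let
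$\{g_i\}$ be the union of bases adapted to these filtrations, with
exponents $k_i$.

The finiteness of the norms $\Vert g_i\tau^{k_i}\Vert$ is the second
assertion. Moreover $G=\sum h_i(\tau)g_i$, where $h_i$ vanishes to order
at least $k_i$ at $0$. Since $u\leq0$, the bound on $\Vert G\Vert$ bounds
the $h_i$ in $L^2(\mathbb D)$. Hence $|h_i(\tau)|\leq C_m|\tau|^{k_i}$ for
$|\tau|^2\leq e^{-1}$. Evaluating at $(x,\tau_0)$ gives the first
assertion.
\end{proof}

The next proposition is the main construction. It produces a test
configuration whose potentials approximately solve an equation of
Aubin-Yau type. For a Reeb field $\zeta$ near $\xi$ we again use a prime
to mark $\zeta$-degrees and $\zeta$-potentials.

\begin{prop}\label{envelope prop}
Let $g_i$ be finitely many non-constant homogeneous functions with no
common zero on $S$, and let $k_i\geq0$ be integers. Let $\beta>\Lambda$ be
an integer, and $\epsilon=1/\beta$. For rational $\zeta$ sufficiently
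close to $\xi$, set
\[
\varphi_t=\max_i\frac{\log|g_i|^2-k_it}{\lambda'(g_i)} .
\]
Then there is a $T$-equivariant test configuration $w\leq0$ with reduced
central fibre, whose potentials with respect to $\xi$ satisfy, as
$t\to\infty$,
\begin{enumerate}
\item[(a)] $\varphi_t-O(1)\leq\psi_t\leq O(1)$;
\item[(b)] $\log\int e^{(\beta+\epsilon)\psi_t-(\beta-\Lambda)\varphi_t}
d\mu\leq o(t)$;
\item[(c)] $\log(\mu_{\psi_t}/\mu)\leq(\beta-\epsilon)\psi_t
-(\beta-\Lambda)\varphi_t+O(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(X,\Delta,L)$ be the quotient by $\zeta$, and let $N$ denote a
sufficiently divisible integer. For $f\neq0$ of $\zeta$-degree $d>0$,
define
\begin{equation}\label{w def}
w(f)=-\frac d\beta\lim_{t\to\infty}\frac1t\log\int_S|f|^{2\beta/d}
e^{-(\beta-\Lambda)\varphi_t}d\mu ,
\end{equation}
and set $w=0$ on non-zero constants. We will see that the limit exists.
Note that $w$ is $T$-invariant and $w(f^k)=kw(f)$. Also $w\leq0$, because
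$\varphi_t$ is bounded above.

\smallskip\noindent\emph{Step 1: finite generation.}
The sections $(g_i\tau^{k_i})^{N/\lambda'(g_i)}$ of $NL$ generate an ideal
on $X\times\C$ which is trivial for $\tau\neq0$. Let $\cZ$ be a
$\C^*$-equivariant log resolution of this ideal and of the pair
$(X\times\C,\Delta\times\C+X\times\{0\})$. Let $\pi:\cZ\to X$ be the
projection, and $\cZ_0=\sum e_kZ_k$ the central fibre. The ideal pulls
back to $\mathcal O(-ND)$, where $D=\sum d_kZ_k$. Then $\pi^*L-D$ is
semiample, and $\varphi=\log|s_D|^2+O(1)$. Write
\begin{equation}\label{discrepancy}
K_\cZ+\Gamma+\sum(1-A_k)Z_k=\pi^*(K_X+\Delta)+\cZ_0 ,
\end{equation}
where $\Gamma$ is horizontal. Its coefficients are less than $1$, since
$(X,\Delta)$ is klt.

Take normal crossing coordinates on $\cZ$, in which $Z_k=\{z_k=0\}$ and
$|\tau|\asymp\prod|z_k|^{e_k}$. Multiplied by $|d\tau/\tau|^2$, the
integrand in \eqref{w def} is bounded by a multiple of
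\[
\prod_k|z_k|^{2p_k}\left|\frac{dz_k}{z_k}\right|^2,\qquad
p_k=\frac\beta d\,\mathrm{ord}_{Z_k}f+A_k-(\beta-\Lambda)d_k ,
\]
times an integrable density in the remaining coordinates. Near a general
point of each $Z_k$ the two sides are comparable. Hence the integral in
\eqref{w def} lies between constant multiples of $e^{-p_*t}$ and
$t^ne^{-p_*t}$, where $p_*=\min p_k/e_k$. Therefore
\begin{equation}\label{w formula}
w(f)=\min_k\frac1{e_k}\left(\mathrm{ord}_{Z_k}f
+\frac d\beta\big(A_k-(\beta-\Lambda)d_k\big)\right),
\end{equation}
where $\mathrm{ord}_{Z_k}f$ means $N^{-1}\mathrm{ord}_{Z_k}f^N$. So $w$
defines a multiplicative filtration of $\cH$, whose values have bounded
denominators. It is compatible with the weight decomposition, by
$T$-invariance.

Formula \eqref{w formula} says that, for sufficiently divisible $d$ and
integral $a$, we have $w(f)\geq a$ exactly when $\tau^{-a}f$ is a section
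of $(d/\beta)\mathcal D$, where
\[
\mathcal D=\beta\pi^*L+\sum\big(A_k-(\beta-\Lambda)d_k\big)Z_k .
\]
The divisor $\cZ_0$ is principal. By \eqref{discrepancy}, for small
rational $\delta>0$ we thus have
\[
\mathcal D\sim_\Q K_\cZ+\Gamma+\sum(1-\delta e_k)Z_k
+\pi^*(\Lambda L-K_X-\Delta)+(\beta-\Lambda)(\pi^*L-D).
\]
The divisor $\Lambda L-K_X-\Delta$ is semiample, since its $N$-th multiple
is generated by the sections
$\sigma_a^Nx_b^{N(\Lambda-\kappa_a(\zeta))/\lambda'(x_b)}$. The negative
part $\Gamma^-$ of $\Gamma$ is horizontal and exceptional over
$X\times\C$, so adding it to $\mathcal D$ does not change the section
ring. Choosing a general $\Q$-divisor equivalent to the last two terms, we
obtain a klt pair $(\cZ,\Theta)$ with
$K_\cZ+\Theta\sim_\Q\mathcal D+\Gamma^-$. This divisor is big over $\C$.
By \cite[Theorem 1.2]{BCHM}, the section ring of a multiple of
$\mathcal D$ is a finitely generated $\C[\tau]$-algebra.

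Since $w(f^k)=kw(f)$, the Rees algebra of $w$ is integral over this ring.
It lies in a finite extension of the fraction field, so it is finitely
generated too. Homogeneous generators $\tau^{-w_i}f_i$, with
$w_i=w(f_i)$, exhibit $w$ as a test configuration. The identity
$w(f^k)=kw(f)$ also shows that the central fibre is reduced.

\smallskip\noindent\emph{Step 2: proof of (a) and (b).}
We take $\zeta$ so close to $\xi$ that
$|\lambda/\lambda'-1|\leq\epsilon/\beta$ on all non-zero weights. Since
$w_i\leq0$, \eqref{max} gives $\psi_t\leq O(1)$ and
\begin{equation}\label{compare}
(\beta+\epsilon)\psi_t-O(1)\leq\beta\psi'_t\leq
(\beta-\epsilon)\psi_t+O(1).
\end{equation}
Applying \eqref{w def} to each $f_i$, and using \eqref{max} for $\zeta$,
we get
\begin{equation}\label{b prime}
\int e^{\beta\psi'_t-(\beta-\Lambda)\varphi_t}d\mu\leq e^{o(t)} .
\end{equation}
Together with \eqref{compare}, this proves (b).

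Next consider
$f=g_i^{N(\beta-\Lambda)/\lambda'(g_i)}x_b^{N\Lambda/\lambda'(x_b)}$,
which has $\zeta$-degree $N\beta$. By \eqref{w def} and the definition of
$\varphi_t$, we have $w(f)\geq-N(\beta-\Lambda)k_i/\lambda'(g_i)$. Apply
\eqref{section bound} for $\zeta$, and take the maximum over $i$ and $b$.
This gives $(\beta-\Lambda)\varphi_t\leq\beta\psi'_t+O(1)$. Now (a)
follows from \eqref{compare}, since $\varphi_t\leq O(1)$ and
$\Lambda\geq\epsilon$.

\smallskip\noindent\emph{Step 3: proof of (c).}
Fix $B$, $a$, $b$ and $i$. The contraction $\sigma_a\cdot df_B$ is a
regular function on $Y^*$, hence on $Y$. Assuming it is not zero, define
\[
f=(\sigma_a\cdot df_B)^N\,x_b^{N(\Lambda-\kappa_a(\zeta))/\lambda'(x_b)}
\,g_i^{N(\beta-\Lambda)/\lambda'(g_i)},\qquad
\bar w=w_B-\frac{(\beta-\Lambda)k_i}{\lambda'(g_i)} .
\]
The $\zeta$-degree of $f$ is $N(\lambda'_B+\beta)$. We claim that
$w(f)\geq N\bar w$. On $S$ we have
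\[
|f|^{2/N}e^{\bar wt}\leq
C|df_B|^2e^{w_Bt+(\beta-\Lambda)\varphi_t}.
\]
Put $s=\beta/(\lambda'_B+\beta)$, so that $s\lambda'_B=(1-s)\beta$. Then
\begin{multline*}
e^{s\bar wt}\int|f|^{2s/N}e^{-(\beta-\Lambda)\varphi_t}d\mu\\
\leq C\int\left(|df_B|^2e^{w_Bt-\lambda'_B\psi'_t}\right)^s
\left(e^{\beta\psi'_t-(\beta-\Lambda)\varphi_t}\right)^{1-s}d\mu .
\end{multline*}
The first bracket has bounded integral, by \eqref{jacobian} for $\zeta$.
The second has integral at most $e^{o(t)}$, by \eqref{b prime}. H\"older's
inequality and \eqref{w def} prove the claim.

We now return to $\xi$. The difference
$\lambda(f)/N-\lambda_B-\beta$ involves only the fixed data $\sigma_a$,
$x_b$, $g_i$ and $\beta$, and it tends to zero as $\zeta\to\xi$. So we may
assume from the outset that it is at least $-\epsilon$. Since
$\psi_t\leq O(1)$, the claim and \eqref{section bound} give
\[
|f|^{2/N}e^{\bar wt}\leq Ce^{(\lambda_B+\beta-\epsilon)\psi_t}.
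\]
The $\sigma_a$ have no common zero on $S$, and neither do the $x_b$.
Taking the maximum over $a$, $b$ and $i$, we obtain
\[
|df_B|^2e^{w_Bt-\lambda_B\psi_t}\leq
Ce^{(\beta-\epsilon)\psi_t-(\beta-\Lambda)\varphi_t}.
\]
Summing over $B$ and using \eqref{jacobian} proves (c).
\end{proof}

\begin{prop}\label{approx prop}
Let $u^j_t$, $0\leq t\leq\ell_j$, be geodesics with smooth endpoints
satisfying \eqref{normalized}, with $\ell_j\to\infty$. Suppose that
$M(u^j_t)\leq-a_jt$, where $a_j\to a\in\R$, and that
$\nu_j=(\dot u^j_0)_*\mu$ converges weakly to $\nu$. Then for each integer
$\beta>\Lambda$ there is a $T$-equivariant test configuration $w$ such
that:
\begin{enumerate}
\item $\DF(w)\leq-a+C\beta^{-\gamma}$;
\item the mean of $\nu_w$ lies in $[-1,-1+C/\beta]$;
\item $w\leq0$, and $w$ vanishes on some non-constant homogeneous
function;
\item $\nu_w$ stochastically dominates $\nu$, that is,
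$\nu_w([x,\infty))\geq\nu([x,\infty))$ for all $x$.
\end{enumerate}
The constant $C$ is independent of $\beta$.
\end{prop}

\begin{proof}
In this proof $C$ is independent of $\beta$, $t$ and $j$, while terms
$O(1)$ may depend on $\beta$. By Lemma~\ref{energy lem}(1),
\begin{equation}\label{ent bound}
\Ent(u^j_t)\leq Ct,\qquad-\int u^j_t\,d\mu_{u^j_t}\leq Ct .
\end{equation}
After passing to a subsequence, the $u^j$ converge in $L^1_{loc}$ to a
subgeodesic $u_t\leq0$, $t>0$, and $u^j_t\to u_t$ in $L^1(S)$ for almost
every $t$. For such $t$, Lemma~\ref{energy lem}(4) shows that
$e^{-mu^j_t}\to e^{-mu_t}$ in $L^1(S)$ for every $m$.

Apply Lemma~\ref{Demailly lem} with $m=\beta^2$. The $g_i$ have no common
zero on $S$, since otherwise a large power of $e^{-u_t}$ would fail to be
integrable. Thus $\Phi_t$ is continuous. The integral bound in the lemma
shows that there are arbitrarily large $t$, of the kind above, with
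$\int e^{\Phi_t-mu_t}d\mu\leq e^t$. Fix such a $t$, take $j$ large
depending on $t$, and write $v=u^j_t$. Hartogs' lemma gives
$mv\leq\Phi_t+O(1)$. By \eqref{Jensen} and \eqref{ent bound},
\[
\int(\Phi_t-mv)\,d\mu_v\leq\Ent(v)+t+1\leq Ct .
\]

Choose $\zeta$, independent of $t$ and $j$, as in
Proposition~\ref{envelope prop} and with $m<\lambda'(g_i)<m+c_1$. Then
$\Phi_t/m-O(1)\leq\varphi_t\leq\Phi_t/(m+c_1)+O(1)$. Using
\eqref{ent bound} again, for large $t$ we get
\begin{equation}\label{phi close}
v\leq\varphi_t+O(1),\qquad\int(\varphi_t-v)\,d\mu_v\leq Ct/\beta^2 .
\end{equation}
Let $w$ be the test configuration given by
Proposition~\ref{envelope prop}. Subtract a fixed constant from its
potentials so that $\psi_t\leq0$, and write $\psi=\psi_t$. By (a) there is
a constant $A$, independent of $t$ and $j$, such that
\begin{equation}\label{dominate}
v\leq\psi+A .
\end{equation}
We take $t$ so large that all of the terms $O(1)$ and $o(t)$ below are at
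most $t/\beta$. In particular $E(\psi)\geq-2t$.

Apply \eqref{Jensen} to the exponent in (b), using the measure $\mu_v$,
and integrate (c) against $\mu_\psi$. The terms containing
$\epsilon\psi$ contribute at most $Ct/\beta$. By \eqref{phi close} we may
replace $\varphi_t$ by $v$ in both inequalities, at the same cost. We
obtain
\begin{align}
\Ent(v)&\geq\beta\int(\psi-v)\,d\mu_v+\Lambda\int v\,d\mu_v-Ct/\beta,
\label{ent v}\\
\Ent(\psi)&\leq\beta\int(\psi-v)\,d\mu_\psi+\Lambda\int v\,d\mu_\psi
+Ct/\beta .\label{ent psi}
\end{align}
From \eqref{ent v}, \eqref{ent bound} and \eqref{dominate} it follows that
\begin{equation}\label{I small}
I(\psi,v)\leq\int(\psi+A-v)\,d\mu_v\leq Ct/\beta .
\end{equation}
Subtracting \eqref{ent v} from \eqref{ent psi}, and using
Lemma~\ref{energy lem}(3), we find
\[
\Ent(\psi)-\Ent(v)\leq-\beta I(\psi,v)+\Lambda\int v\,(d\mu_\psi-d\mu_v)
+Ct/\beta\leq C\beta^{-\gamma}t .
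\]
Similarly, Lemma~\ref{energy lem}(2) and (3), together with
\eqref{I small}, give
\[
|J^{\Ric}(\psi)-J^{\Ric}(v)|\leq C\int(\psi+A-v)\,d\mu_{(\psi+v)/3}
\leq C\beta^{-\gamma}t .
\]
Thus $M(\psi_t)\leq(-a_j+C\beta^{-\gamma})t$. Letting $j\to\infty$ and
then $t\to\infty$, we obtain (1) from Proposition~\ref{slope prop}.

By \eqref{dominate}, \eqref{I small} and Lemma~\ref{energy lem}(1), we
have $-A\leq E(\psi_t)+t\leq Ct/\beta$. So Lemma~\ref{DH lem} gives (2).
Since $\sup v=0$, we have $\sup\psi_t\geq-A$ for arbitrarily large $t$. By
\eqref{max} this forces $\max w_i=0$, which proves (3).

Finally, let $z$ be the geodesic on $[0,t]$ from $0$ to $\psi_t+A$. By
\eqref{dominate} and the maximum principle, $u^j\leq z$ on $[0,t]$ for
large $j$. Hence $\dot u^j_0\leq\dot z_0$, and $(\dot z_0)_*\mu$
stochastically dominates $\nu_j$. This order is closed under weak limits.
Letting $j\to\infty$, and then $t\to\infty$ using Lemma~\ref{DH lem}, we
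obtain (4).
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{main thm}]
The inequality $\geq$ is Proposition~\ref{lower prop}. For the converse,
let $0<c<\Cal_p(Y,\xi)$, and take the geodesics of
Proposition~\ref{geod prop}. Since $M(u^j_t)\geq-J^{\Ric}(u^j_t)\geq-Ct$,
the numbers $\cN_j(\nu_j)$ are bounded. The measures $\nu_j$ are supported
in $(-\infty,0]$ and have mean $-1$, so they are tight. Passing to a
subsequence, we may assume that $\cN_j(\nu_j)\to b$ and that
$\nu_j\to\nu$ weakly. Proposition~\ref{approx prop} gives test
configurations $w_\beta$ with
\begin{equation}\label{DF bound}
\DF(w_\beta)\leq-cb+C\beta^{-\gamma}.
\end{equation}

Let $Q$ and $Q_\beta$ be the quantile functions of $\nu$ and
$\nu_{w_\beta}$ on $(0,1)$. By (3) and (4) of that proposition,
$Q\leq Q_\beta\leq0$. Fatou's lemma gives $\int Q\geq-1$, while
$\int Q_\beta\to-1$ by (2). Hence $\int Q=-1$, and $Q_\beta\to Q$ in
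$L^1$. In particular the first moments of the $\nu_j$ converge to that of
$\nu$, so $\nu_j\to\nu$ in $W_1$. For every $K$ we therefore have
$\cN_K(\nu)=\lim\cN_K(\nu_j)\leq b$, and so
\[
\Vert\nu\Vert_q\leq b .
\]

Lemma~\ref{top lem} applies to each $w_\beta$, and in the limit it shows
that $0$ lies in the support of $\nu$. Since $\nu$ has mean $-1$, it is
not a point mass. Thus $\Vert\nu\Vert_q>0$, and $w_\beta$ has non-zero
norm for large $\beta$.

If $q<\infty$, then $Q\in L^q$ and $|Q_\beta|\leq|Q|$, so
$\Vert w_\beta\Vert_q\to\Vert\nu\Vert_q$ by dominated convergence. If
$q=\infty$, the norm is half the diameter of the support. The support of
$\nu_{w_\beta}$ lies in the convex hull of that of $\nu$, so
$\Vert w_\beta\Vert_\infty\leq\Vert\nu\Vert_\infty$. In either case
\eqref{DF bound} gives
\[
\liminf_{\beta\to\infty}\frac{-\DF(w_\beta)}{\Vert w_\beta\Vert_q}
\geq\frac{cb}{\Vert\nu\Vert_q}\geq c .
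\]
Since $c<\Cal_p(Y,\xi)$ was arbitrary, the proof is complete.
\end{proof}

\section{Applications and Examples}

Let $T_\xi$ be the closure of the Reeb flow. Every compatible metric is
$T_\xi$-invariant.

\begin{proof}[Proof of Corollary~\ref{main cor}]
By Proposition~\ref{lower prop}, test configurations of norm zero have
$\DF\geq0$. Theorem~\ref{main thm}, with $T=T_\xi$ and $p=\infty$, then
says that K-semistability is equivalent to $\Cal_\infty(Y,\xi)=0$.
\end{proof}

The same argument works for each $p$. Thus if the scalar curvature can be
made close to a constant in $L^1$, then it can be made close to a constant
uniformly.

Next we show that symmetry costs nothing. For polarized manifolds, the
statement about K-semistability was proved, for any reductive group, by
Tian-Zhang~\cite{TZ}.

\begin{cor}
The number $\Cal_p(Y,\xi)$ does not depend on the torus $T\supset T_\xi$.
In particular, $(Y,\xi)$ is K-semistable as soon as $\DF(w)\geq0$ for all
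test configurations that are equivariant for one such torus.
\end{cor}

\begin{proof}
Enlarging the torus can only increase the infimum in
Theorem~\ref{main thm}, and can only decrease the supremum. The two are
equal for each torus.
\end{proof}

\begin{cor}
The function $\xi\mapsto\Cal_p(Y,\xi)$ is continuous on the Reeb cone.
\end{cor}

\begin{proof}
The link of a $T$-invariant compatible metric determines a compatible
metric for every Reeb field, and this metric varies smoothly with the Reeb
field. So $\Cal_p$ is an infimum of continuous functions, and is upper
semicontinuous. For a fixed test configuration, $\DF(w)$ is continuous in
$\xi$. So is $\Vert w\Vert_q$, since $\nu_w$ is the distribution of $H$ on
the link of $Y_0$. By Theorem~\ref{main thm}, $\Cal_p$ is also lower
semicontinuous.
\end{proof}

Finally, we give a quantitative form of the Lichnerowicz obstruction
of~\cite{GMSY}. Let $f$ be a homogeneous function of degree $\lambda>0$,
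and let $w$ be the filtration by powers of the ideal $(f)$. The
computation in \cite[Section 6]{CS} gives
\[
\DF(w)=1-\frac{\hat R}{n(n+1)\lambda},\qquad
a_0(\xi-\epsilon\eta)=\frac{a_0(\xi)}{1-\epsilon/\lambda}.
\]
By \eqref{DH}, $\nu_w$ is the image under $x\mapsto x/\lambda$ of the
measure $n(1-x)^{n-1}dx$ on $[0,1]$. Hence
\[
\Vert w\Vert_\infty=\frac1{2\lambda},\qquad
\Vert w\Vert_1=\frac{n(1-2^{-1/n})}{(n+1)\lambda}.
\]
Writing $\delta=\hat R/(n(n+1))-\lambda$, we conclude that every
compatible metric satisfies
\[
\Vert R-\hat R\Vert_{L^1}\geq2\delta,\qquad
\sup|R-\hat R|\geq\frac{(n+1)\,\delta}{n(1-2^{-1/n})}.
\]

\end{document}
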